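# Tridiagonal operators and Baker's patchwork conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a function holomorphic in the closed unit disk whose whole diagonal Padé sequence converges, on an open subset of the disk, to a different function. This disproves Baker's patchwork conjecture and answers a question of Lubinsky. The example comes from a bounded nonsymmetric tridiagonal operator. We also show that, for every function meromorphic in the unit disk and holomorphic at 0, some subsequence converges to the correct value at each point of $|z|\le1/200$.

## 1. Introduction

Let $B_1,B_2,\dots$ be nonconstant complex polynomials. We associate with them a matrix and a continued fraction:
$$
T(\lambda)=\begin{pmatrix}B_1&1&0&\cdots\\-1&B_2&1&\cdots\\0&-1&B_3&\ddots\\ \vdots&\vdots&\ddots&\ddots\end{pmatrix},
\qquad \frac{1|}{|B_1}+\frac{1|}{|B_2}+\cdots . \tag{1}
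$$
The numerators $P_k$ and denominators $Q_k$ of the convergents solve
$$u_k=B_ku_{k-1}+u_{k-2},\qquad k\ge1, \tag{2}$$
with $P_{-1}=Q_0=1$ and $P_0=Q_{-1}=0$. Hence
$$P_kQ_{k+1}-Q_kP_{k+1}=\pm1. \tag{3}$$

Every nonrational function $\phi$ that is holomorphic and zero at infinity has a unique expansion (1). If $d_k=\deg Q_k$, then $r_k=Q_k\phi-P_k=O(\lambda^{-d_{k+1}})$, and the $n$th diagonal Padé approximant is $\pi_n=P_k/Q_k$ for $d_k\le n<d_{k+1}$. A substitution $\lambda=\rho/z-L$ turns $\phi$ into a function $f(z)$ and $\pi_n$ into its approximant $[n/n]$ at $z=0$ (see [4], [13]).

Suppose that $B_k=c_k(\lambda-b_k)$ with $b_k,c_k,1/c_k$ bounded. Then $T(\lambda)=\operatorname{diag}(c_k)(\lambda I-A)$ for a bounded tridiagonal operator $A$ in $\ell^2$. On its resolvent set $\Omega(A)$ we have the Weyl function $(T(\lambda)^{-1}e_1,e_1)$, which equals $\phi$ near infinity. Aptekarev, Kaliaguine and Van Assche [2] proved that at each point of $\Omega(A)$ a subsequence of $\pi_n$ converges to the Weyl function. Their idea was to combine (3) with the geometric decay of the entries of the resolvent [9]. It was developed further in [5] and [6].

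For a general function meromorphic in the unit disk, Baker, Gammel and Wills conjectured that a subsequence of $[n/n]$ converges locally uniformly away from the poles. Lubinsky [11] and Buslaev [8] found counterexamples. In both, different subsequences still converge at different points. Lubinsky therefore asked whether, for $f$ holomorphic in the unit disk, some subsequence must converge to $f$ at a given point [11, §8]. Baker [3] proposed the *patchwork conjecture* (see also [12]): if $f$ is holomorphic in $|z|\le1$ except for finitely many nonzero interior poles, then there are finitely many subsequences such that at each point of the disk one of them converges to $f$.

We answer both questions in the negative. By [2], the approximants follow the Weyl function on $\Omega(A)$, so we look for an operator whose Weyl function differs from the continuation of $\phi$ inside its disk of holomorphy. The tool is **theorem 1**, a criterion for continuing $\phi$ across the spectrum. It leads to our main result.

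**Theorem 2.** *There are a function $f$ holomorphic in a neighborhood of $|z|\le1$, a closed disk $\Delta\subset\{|z|<1\}$, and a function $f^*$ holomorphic on $\Delta$ such that*
$$[n/n]\to f^*\ \text{ uniformly on }\Delta,\qquad f^*(z)\ne f(z)\ \text{ for every }z\in\Delta .$$
*The convergence holds along the whole sequence, at a geometric rate.*

The other ingredient of [2], identity (3), can be used without any bound on the $B_k$. It shows that such an example is impossible near the origin. Let $\chi(a,b)=|a-b|(1+|a|^2)^{-1/2}(1+|b|^2)^{-1/2}$ be the chordal distance.

**Theorem 3.** *Let $f$ be meromorphic in $|z|<1$ and holomorphic at $0$. There is a constant $C$ such that, for infinitely many $n$,*
$$\max_{|z|\le1/200}\ \min\big\{\chi(f,[n/n]),\ \chi(f,[n+1/n+1])\big\}\le C\,(0.99)^n .$$
*If $f$ is meromorphic in $\mathbb C$, the minimum tends to zero locally uniformly in $\mathbb C$ along a subsequence.*

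Thus Lubinsky's question has a positive answer at *every* point for entire functions. The Nuttall–Pommerenke theorem [4] gives a convergent subsequence only outside an unspecified exceptional set.

Section 2 contains theorem 1 and the two propositions behind it. Theorems 2 and 3 are proved in section 3.

## 2. Continuation of the Weyl function across the spectrum

We take $B_k=F(k,\lambda)$ with $F$ analytic in the index, and study
$$y(x-1)-y(x+1)=F(x,\lambda)\,y(x) \tag{4}$$
for complex $x$. Solving such an equation by an integral equation on a curve transversal to the real direction is an idea from the complex WKB method of Buslaev and Fedotov [7], [10]. Rotating the variable to continue a resolvent is familiar from complex scaling [1]. We prove the version that we need.

Call a curve $\Gamma=\{X(t)+it:t\in\mathbb R\}$ *admissible* if $X$ is continuous and piecewise $C^1$, and
$$X(0)=0,\qquad 0.9\le X'(t)\operatorname{sign}t\le1.1 .$$
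We orient $\Gamma$ upward and write $\Gamma_\pm$ for its parts with $\pm t\ge0$. Put
$$h(x)=\operatorname{Re}x-X(\operatorname{Im}x),\qquad \Sigma_a=\{|h(x)|<a\},\qquad E(x)=e^{\pi|\operatorname{Im}x|/2}.$$
The Lipschitz constant of $h$ is less than $3/2$.

Let $\kappa(w)$ be the solution of $w=2\sinh\kappa$ that maps $\operatorname{Re}w>0$ onto the half-strip $\operatorname{Re}\kappa>0$, $|\operatorname{Im}\kappa|<\pi/2$. Continue it to the plane slit along the horizontal rays $\pm2i-[0,\infty)$. Set
$$\nu_\pm=\kappa\pm i\pi/2,\qquad\text{so that}\qquad w=\mp2i\cosh\nu_\pm .$$
The function $\nu_+$ vanishes at $-2i$ and changes sign across the lower slit. Hence $\nu_+^2$ is holomorphic off the upper slit. Likewise $\nu_-^2$ is holomorphic off the lower slit.

Given $0<r\le1/2$ and $0<\eta\le r/2$, define
$$W_\pm=\{|w|<8,\ \operatorname{Re}w>-\eta\}\setminus\{\operatorname{Re}w\le0,\ |w\mp2i|\le r\}.$$
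We fix $\eta=\eta(r)$ so small that, for $w\in W_\pm$ and $0.9\le\mu\le1.1$,
$$|\operatorname{Re}(\nu_\pm(\mu\pm i))|<\pi,\qquad |\operatorname{Re}(\nu_\pm(\mu\mp i))|<2\pi . \tag{5}$$
To see that this is possible, take the upper signs. If $\operatorname{Re}w\ge0$ and $|w|\le8$, then $\nu_+=a+ib$ with $0\le a\le\operatorname{arsinh}4<2.1$ and $0\le b\le\pi$. The left sides of (5) are $|\mu a-b|$ and $\mu a+b$, so (5) holds unless $w=2i$. The rest of $W_+$ lies within $\eta$ of the compact set $\{\operatorname{Re}w=0,\ |w|\le8,\ |w-2i|\ge r/2\}$, and continuity applies. The lower signs follow by conjugation.

Fix compact sets $K_\pm\subset W_\pm$. In propositions 1 and 2 and in the statement of theorem 1, the positive constants depend only on these sets, and not on $\Gamma$ or $F$.

**Proposition 1.** *The kernels*
$$G_\pm(u,w)=\mp\,\frac{e^{\mp i\pi u/2}\sinh(\nu_\pm u)}{2\sinh\nu_\pm\,\sin\pi u}$$
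*are holomorphic in $w\in W_\pm$ and meromorphic in $u$. Their poles are simple and lie at nonzero integers. The residues at $u=1$ and $u=-1$ equal $1/(2\pi i)$, and*
$$G_\pm(u-1,w)-G_\pm(u+1,w)=wG_\pm(u,w). \tag{6}$$
*If $\Gamma$ is admissible, $s\in\Gamma_\pm$, $w\in K_\pm$, $x\in\Sigma_{3/2}$ and $u=x-s$, then*
$$|G_\pm(u,w)|\le C\,\frac{E(x)}{E(s)}\,e^{-c|u|}\Big(1+\frac1{|u-1|}+\frac1{|u+1|}\Big). \tag{7}$$

*Proof.* Since $G_-(\bar u,\bar w)=-\overline{G_+(u,w)}$, it suffices to treat $G_+$. Write $\nu=\nu_+$. The kernel is even in $\nu$, and in $W_+$ the factor $\sinh\nu$ vanishes only at $\nu=0$, a removable singularity. This gives holomorphy in $w$. The residues and (6) follow by substitution, using $w=-2i\cosh\nu$.

We have $|\operatorname{Re}u|\le3/2+1.1|\operatorname{Im}u|$. If $|\operatorname{Im}u|\le1/4$, then $|\operatorname{Re}u|<1.8$, and (7) follows by compactness. Otherwise the inequality $|\sinh\zeta|\le|\zeta|e^{|\operatorname{Re}\zeta|}$ gives
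$$|G_+|\le C|u|\exp\big(\tfrac\pi2\operatorname{Im}u+|\operatorname{Re}(\nu u)|-\pi|\operatorname{Im}u|\big).$$
Let $t=\operatorname{Im}x$ and $b=\operatorname{Im}s\ge0$. With suitable $\mu,\mu'\in[0.9,1.1]$ we have
$$
\begin{aligned}
u&=h(x)+(t-b)(\mu+i), & e^{\frac\pi2\operatorname{Im}u}&=E(x)/E(s) &&(t\ge0),\\
u&=h(x)+|t|(\mu'-i)-b(\mu+i), & e^{\frac\pi2\operatorname{Im}u}&=e^{-\pi|t|}E(x)/E(s) &&(t<0).
\end{aligned}
$$
The inequalities (5) hold on $K_+$ with a uniform margin. In both cases they give $|G_+|\le C|u|e^{-c|\operatorname{Im}u|}E(x)/E(s)$, which implies (7) with a smaller $c$. ∎

Now let $\Lambda\subset\mathbb C$ be a domain and $\Gamma$ an admissible curve. Let $F$ be bounded and holomorphic in $\{\operatorname{Re}x>-2\}\times\Lambda$, with
$$F(\Gamma_\pm\times\Lambda)\subset K_\pm,\qquad |\partial_xF|\le\delta . \tag{8}$$
Write $\kappa_0=\kappa(F(0,\lambda))$.

**Proposition 2.** *There is $\delta_0>0$ such that, if $\delta\le\delta_0$, then (4) has a solution $y$ holomorphic in $\Sigma_{3/2}$ with*
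$$|y(x)-e^{-\kappa_0x}|\le C\delta E(x)\qquad\text{for }|h(x)|\le1 . \tag{9}$$
*For each such $x$, the value $y(x)$ is holomorphic in $\lambda\in\Lambda$.*

*Proof.* We suppress $\lambda$. Put $y_0(x)=e^{-\kappa_0x}$ and $G(x,s)=G_\pm(x-s,F(s))$ for $s\in\Gamma_\pm$. Since $F(0)\in K_+\cap K_-$, (5) gives $\operatorname{Re}(\kappa_0(\mu\pm i))\ge c-\pi/2$. Therefore $|y_0(x)|\le CE(x)e^{-c|x|}$ in $\Sigma_{3/2}$. Consider the equation
$$g(x)=(F(x)-F(0))\,y_0(x)+\int_\Gamma(F(x)-F(s))\,G(x,s)\,g(s)\,ds \tag{10}$$
in the space of continuous functions on $\Gamma$ with norm $\sup|g|/E$.

We have $|F(x)-F(s)|\le\delta|x-s|$, and $|x-s\pm1|\ge1/3$ for $x\in\Sigma_{1/2}$, $s\in\Gamma$. So the free term has norm at most $C\delta$, and by (7) so does the integral operator. For small $\delta$ the Neumann series gives a solution of norm at most $C\delta$, holomorphic in $\lambda$. The right side of (10) extends it holomorphically to $\Sigma_{1/2}$, with $|g|\le C\delta E$ there.

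For $|h(x)|\neq1$ let $v(x)=\int_\Gamma G(x,s)g(s)\,ds$, and define
$$
y(x)=y_0(x)+v(x)+\begin{cases}
g(x+1), & -3/2<h(x)<-1,\\
0, & |h(x)|<1,\\
-g(x-1), & 1<h(x)<3/2 .
\end{cases}
$$
The residues of the kernel equal $1/(2\pi i)$. By the Sokhotski–Plemelj formula, the added terms cancel the jumps of $v$ on $\Gamma\pm1$. Thus $y$ is holomorphic in $\Sigma_{3/2}$. For $0<h(x)<1/2$, (6) gives
$$
\begin{aligned}
y(x-1)-y(x+1)-F(x)y(x)={}&g(x)+(F(0)-F(x))y_0(x)\\
&+\int_\Gamma(F(s)-F(x))G(x,s)g(s)\,ds .
\end{aligned}
$$
This vanishes by (10), so (4) holds throughout $\Sigma_{1/2}$.

Finally, if $|h(x)|\le1$, write $(y-y_0)(x)$ as its area mean over the disk of radius $1/4$ about $x$. The singularities in (7) are integrable with respect to area. This gives (9) and the holomorphy in $\lambda$. ∎

**Theorem 1.** *There is $\delta_1>0$ with the following property. Suppose that (8) holds with $\delta\le\delta_1$, and that $\Lambda$ contains a disk $\Lambda_0$ on which $|F(k,\lambda)|\ge7$ for all $k\ge1$. Then the continued fraction with $B_k=F(k,\lambda)$ converges in $\Lambda_0$. Its value continues to a function $\phi$ holomorphic in all of $\Lambda$, and*
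$$|\phi-e^{-\kappa_0}|\le C\delta\quad\text{in }\Lambda. \tag{11}$$

*Proof.* Put $\phi=y(1)/y(0)$. For small $\delta$, (9) shows that $\phi$ is holomorphic and satisfies (11). It remains to identify $\phi$ in $\Lambda_0$.

Equation (4) continues $y$ holomorphically to $\{h>-3/2\}$. Since $F$ is bounded, (4) and (9) show that $y$ has at most exponential growth in $\{h\ge0\}$. This region lies in the sector $\operatorname{Re}x\ge0.9|\operatorname{Im}x|$, whose opening is less than $\pi$. On its boundary $\Gamma$,
$$|y(x)|\le CE(x)\le Ce^{(7/4)\operatorname{Re}x},$$
because $\pi/1.8<7/4$. The Phragmén–Lindelöf principle, applied to $y(x)e^{-7x/4}$, gives $|y(k)|\le Ce^{7k/4}$ for $k\ge0$.

Induction in (2) and (4) yields
$$Q_ky(1)-P_ky(0)=(-1)^ky(k+1).$$
In $\Lambda_0$ we also have $|Q_k|\ge6|Q_{k-1}|$, hence $|Q_k|\ge6^k$. Since $e^{7/4}<6$, it follows that $P_k/Q_k\to\phi$ there. ∎

## 3. Pointwise convergence of Padé approximants

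For $B_k=\lambda$ the spectrum is $[-2i,2i]$. We shall perturb the two ends of this segment by functions $\varepsilon p$ and $\varepsilon q$ of the index. Theorem 1 restricts the sign of $\operatorname{Re}p$ only on $\Gamma_+$ and that of $\operatorname{Re}q$ only on $\Gamma_-$. The operator, however, depends on real indices, and there the sign of $\operatorname{Re}(p+q)$ can be the opposite one.

**Proposition 3.** *There are an admissible curve $\Gamma$ and functions $p,q$ holomorphic in $\operatorname{Re}\xi>0$ such that $p,q,p',q'$ are bounded in $\operatorname{Re}\xi\ge1/2$ and*
$$\operatorname{Re}p\ge1\ \text{ on }1+\Gamma_+,\qquad \operatorname{Re}q\ge1\ \text{ on }1+\Gamma_-,$$
$$\operatorname{Re}(p+q)(\xi)\le-2\quad\text{for all large real }\xi .$$

*Proof.* Let $\tau=1/100$ and $S_\pm=\log\xi\mp i\pi/4$. Put
$$p_0=\frac{2i}\tau\cos S_++\cos2S_+,\qquad q_0=\frac{2i}\tau\cos S_-+i\coth\frac\pi2\,\sin2S_- .$$
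For $\xi=e^s>0$,
$$\operatorname{Re}p_0=-\frac2\tau\sinh\frac\pi4\,\sin s+\cosh\frac\pi2\,\cos2s=-\operatorname{Re}q_0 .$$
On the ray $\xi_-(s)=e^{s-i\pi/4}$ the number $S_-$ is real, so $\operatorname{Re}q_0=0$. On the curve $\xi_+(s)=\exp(s+i\pi/4+i\tau\sin s)$,
$$
\begin{aligned}
\operatorname{Re}p_0&=\frac2\tau\sin s\,\sinh(\tau\sin s)+\cos2s\,\cosh(2\tau\sin s)\\
&\ge2\sin^2s+\cos2s-(\cosh2\tau-1)>0.99 .
\end{aligned}
$$

The tangents of $\xi_\pm$ have directions within $2\tau$ of $\pm\pi/4$. For large $s_0$, so do the segments from $1$ to $\xi_\pm(s_0)$. These segments, followed by the arcs $\xi_\pm(s)$, $s\ge s_0$, therefore form $1+\Gamma$ for an admissible $\Gamma$. Take
$$p=6p_0-4+a/\xi,\qquad q=6q_0+1+a/\xi .$$
Since $\operatorname{Re}(1/\xi)>0$, the first two inequalities hold on the arcs for every $a>0$, and on the segments for large $a$. On the positive axis, $\operatorname{Re}(p+q)=-3+2a/\xi$. The bounds on $p,q,p',q'$ hold because $\operatorname{Im}\log\xi$ is bounded. ∎

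*Proof of theorem 2.* Let $M\ge1$ bound $|p|,|q|,|p'|,|q'|$ in $\operatorname{Re}\xi\ge1/2$. Set $r=1/(2M)$, take $\eta=\eta(r)\le1/4$ from section 2, and put $\varepsilon=\eta/(20M)$. For $N\ge4$, to be chosen below, define
$$F(x,\lambda)=\lambda+\varepsilon\Big(\frac{p+q}2+\lambda\,\frac{p-q}{4i}\Big),\qquad B_k(\lambda)=F(k,\lambda), \tag{12}$$
where $p$ and $q$ are evaluated at $1+x/N$. The $B_k$ are linear, with bounded coefficients and with leading coefficients within $1/160$ of $1$. They define a bounded tridiagonal operator $A$.

For $|\lambda|\ge3$ we have $|B_k|\ge2.9$ and hence $|Q_k|\ge1.9^k$. By (3), the fraction converges uniformly there. Its value $\phi$ has Padé approximants $\pi_n=P_n/Q_n$.

*Step 1: continuation of $\phi$.* Let
$$\Lambda=\{|\lambda|<7.8,\ \operatorname{Re}\lambda>-\varepsilon/4\},\qquad \Lambda_0=\{|\lambda-7.5|<0.2\}.$$
Let $K_\pm$ consist of those $w$ with $|w|\le7.9$ for which either $\operatorname{Re}w\ge\varepsilon/4$, or both $\operatorname{Re}w\ge-\eta/2$ and $|w\mp2i|\ge3r/2$. These are compact subsets of $W_\pm$, independent of $N$.

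For $\lambda\in\Lambda$ we have $|F-\lambda|\le5\varepsilon M=\eta/4$. Hence $|F|\ge7$ on $\Lambda_0$, and
$$F(x,\lambda)\in K_\pm\quad\text{for all }x,\text{ provided }|\lambda\mp2i|\ge2r. \tag{13}$$
For the remaining $\lambda$ we use
$$F=\lambda+\varepsilon p+\varepsilon(\lambda-2i)\frac{p-q}{4i}=\lambda+\varepsilon q+\varepsilon(\lambda+2i)\frac{p-q}{4i}.$$
If $|\lambda\mp2i|<2r$ and $x\in N\Gamma_\pm$, proposition 3 gives
$$\operatorname{Re}F\ge-\varepsilon/4+\varepsilon-\varepsilon/2=\varepsilon/4 .$$
Thus (8) holds on the admissible curve $N\Gamma$, with $\delta=5\varepsilon M/N$. Fix $N$ so large that theorem 1 applies and $C\delta\le1/2$ in (11).

The set $\Lambda\cap\{|\lambda|>3\}$ is connected and contains $\Lambda_0$. So $\phi$ continues holomorphically to the complement of
$$S=\{|\lambda|\le3,\ \operatorname{Re}\lambda\le-\varepsilon/4\}.$$

*Step 2: continuation of a tail.* Choose $m\ge1$ with $\operatorname{Re}(p+q)(1+k/N)\le-2$ for all $k>m$. Let $\Lambda'=\Lambda\cap\{|\operatorname{Im}\lambda|<1\}$. By (13), theorem 1 also applies to $F(x+m,\lambda)$ on $\Lambda'$. Hence the tail
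$$\phi_m=\frac{1|}{|B_{m+1}}+\frac{1|}{|B_{m+2}}+\cdots$$
continues from $\Lambda_0$ to $\Lambda'$.

In $\Delta_0=\{|\lambda|<\varepsilon/8\}$, the number $w=F(m,\lambda)$ satisfies $|w|\le1/8$. So $e^{-\kappa(w)}=\sqrt{1+w^2/4}-w/2$ has real part greater than $0.9$, and (11) gives
$$\operatorname{Re}\phi_m>0\quad\text{in }\Delta_0. \tag{14}$$
By (3), the map
$$\mathcal M_\lambda(t)=\frac{P_m+tP_{m-1}}{Q_m+tQ_{m-1}}$$
is a bijection of the sphere for every $\lambda$. We have $\phi=\mathcal M_\lambda(\phi_m)$ in $\Lambda_0$, and therefore throughout $\Lambda'$.

*Step 3: the limit of the approximants.* The convex domain $V=\{\operatorname{Re}\lambda+|\lambda|/2<\varepsilon/2\}$ contains $\Delta_0$ and the negative axis. By (12), $\operatorname{Re}B_k\le-\varepsilon/2$ in $V$ for $k>m$.

Let $T_m$ be $T$ with its first $m$ rows and columns deleted. Its off-diagonal part is skew-Hermitian, so
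$$\operatorname{Re}(T_mv,v)\le-\tfrac\varepsilon2\|v\|^2,\qquad\lambda\in V .$$
The same holds for its adjoint and its finite sections. All of them therefore have inverses of norm at most $2/\varepsilon$. Put $v=T_m^{-1}e_{m+1}$ and $\psi=v_{m+1}$. Then $\psi$ is bounded and holomorphic in $V$. Since $(T_mv,v)=\bar\psi$,
$$\operatorname{Re}\psi<0\quad\text{in }V. \tag{15}$$

As in [2], we use the theorem of Demko, Moss and Smith [9]. It states that the inverse of a bounded invertible tridiagonal operator has entries bounded by $C\theta^{|j-k|}$, where $C$ and $\theta<1$ depend only on bounds for the norms of the operator and its inverse. So $v_n\to0$ geometrically, uniformly in $\Delta_0$.

The section of $T_m$ with indices $m+1,\dots,n$ maps $(v_{m+1},\dots,v_n)$ to $e_{m+1}-v_{n+1}e_n$. The upper left entry of its inverse is
$$\psi_n=\frac{1|}{|B_{m+1}}+\cdots+\frac{1|}{|B_n}.$$
Consequently $|\psi-\psi_n|\le2|v_{n+1}|/\varepsilon$. Also $\pi_n=\mathcal M_\lambda(\psi_n)$.

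The function $Q_m+\psi Q_{m-1}$ is not identically zero in $V$, because $\psi$ is bounded and $Q_m/Q_{m-1}\to\infty$ along the negative axis. Choose a closed disk $\Delta_1\subset\Delta_0$ free of its zeros. On $\Delta_1$,
$$\pi_n\to\phi^*:=\mathcal M_\lambda(\psi)$$
uniformly and geometrically. By (14) and (15), $\psi\ne\phi_m$ at every point of $\Delta_1$. Hence $\phi^*\ne\phi$ at every point of $\Delta_1$.

*Step 4: passage to the unit disk.* Put $L=36/\varepsilon$ and $\rho=L-\varepsilon/8$. On $S$,
$$|\lambda+L|^2\le L^2-\varepsilon L/2+9=L^2-9<\rho^2,$$
whereas $|\lambda+L|>\rho$ on $\Delta_0$. Thus $f(z)=\phi(\rho/z-L)$ is holomorphic in a neighborhood of $|z|\le1$. The image $\Delta$ of $\Delta_1$ under $z=\rho/(\lambda+L)$ is a closed disk in $|z|<1$. Taking $f^*(z)=\phi^*(\rho/z-L)$ completes the proof. ∎

**Corollary 1.** *For this $f$ and any $z\in\Delta$, no subsequence of $[n/n](z)$ converges to $f(z)$. The patchwork conjecture is false, even if infinitely many subsequences are allowed.*

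**Remark 1:** The determinant of the Schur complement of $T_m$ in $T$ is $Q_m+\psi Q_{m-1}$. Hence $\Delta_1\subset\Omega(A)$, and $\phi^*$ is the Weyl function there. The approximants have no poles in $\Delta$ for large $n$.

We turn to theorem 3, where the $B_k$ are arbitrary. There is now no bounded resolvent to supply decay. The next proposition replaces it by finding two consecutive terms of a solution whose product is small. Its proof adapts the familiar halving argument for polygons in hyperbolic geometry. We write $\|\cdot\|$ for the maximum modulus on a circle $|\lambda|=R$.

**Proposition 4.** *Let $(u_j)_{j\ge-1}$ solve (2), each $u_j$ being holomorphic in $R\le|\lambda|\le\infty$. Let $k\ge1$ and $n=d_k$. Then there is an index $j$, $-1\le j<k$, such that*
$$|u_ju_{j+1}|\le2n\Big(\frac52\Big)^{4n}\,\frac{\|u_{-1}\|\,\|u_k\|}{\|Q_k\|}\qquad\text{for }|\lambda|\ge5R .$$

*Proof.* Put $D_{s,t}=P_sQ_t-Q_sP_t$ for $s<t$. By (2) and (3),
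$$D_{-1,k}=Q_k,\qquad D_{s,s+1}=\pm1,\qquad \deg D_{s,t}=d_t-d_{s+1}.$$
Every solution of (2) is a combination of $P$ and $Q$, so
$$D_{s,t}\,u_l=D_{l,t}\,u_s+D_{s,l}\,u_t,\qquad s<l<t. \tag{16}$$

We shrink a pair $(s,t)$, maintaining constants $\alpha,\beta$ and a function $H$ with
$$|u_s|\le\alpha H,\qquad|u_t|\le\beta H\qquad\text{on }|\lambda|=R .$$
Initially $(s,t)=(-1,k)$, $\alpha=\|u_{-1}\|$, $\beta=\|u_k\|$ and $H=1$.

Suppose $t\ge s+2$, and let $d=\deg D_{s,t}\ge1$. Let $l$ be the largest index with $d_l\le d_{s+1}+d/2$. Then $s<l<t$, and both $D_{s,l}$ and $D_{l,t}$ have degree at most $d/2$. Replace $H$ by $H\|D_{s,t}\|/|D_{s,t}|\ge H$. With the new $H$, (16) gives
$$|u_l|\le\gamma H,\qquad \gamma=\frac{\alpha\|D_{l,t}\|+\beta\|D_{s,l}\|}{\|D_{s,t}\|}.$$
If $\alpha\|D_{l,t}\|\ge\beta\|D_{s,l}\|$, pass to the pair $(l,t)$ with constants $\gamma,\beta$. Otherwise pass to $(s,l)$ with constants $\alpha,\gamma$. In either case the quantity $\alpha\beta/\|D_{s,t}\|$ at most doubles.

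After at most $1+\log_2n$ steps we reach a pair $(j,j+1)$. Then, on the circle,
$$|u_ju_{j+1}|\le JH^2,\qquad J=2n\|u_{-1}\|\|u_k\|/\|Q_k\| .$$

The polynomials entering $H$ have at most $n+n/2+\cdots\le2n$ zeros $\zeta$ in all. Put $\zeta'=\zeta$ if $|\zeta|\le R$, and $\zeta'=R^2/\bar\zeta$ otherwise. On the circle,
$$H\le\prod_\zeta\frac{2\max(R,|\zeta|)}{|\lambda-\zeta|}=\prod_\zeta\frac2{|1-\zeta'/\lambda|}.$$
The maximum principle now bounds $u_ju_{j+1}\prod_\zeta\big((1-\zeta'/\lambda)/2\big)^2$ by $J$ throughout $|\lambda|\ge R$. For $|\lambda|\ge5R$ we have $|1-\zeta'/\lambda|\ge4/5$, and the assertion follows. ∎

*Proof of theorem 3.* The rational case is trivial. Otherwise put $\phi(\lambda)=f(1/\lambda)-f(0)$. Subtracting a constant changes chordal distances by a bounded factor.

Let $\zeta_1,\dots,\zeta_\ell$ be the poles of $\phi$ in $|\lambda|\ge1.01$, with multiplicity, and let $\omega=\prod(1-\zeta_i/\lambda)$. We apply proposition 4 with $R=40$ and $u_j=\omega r_j$, where $r_{-1}=-1$.

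Take $k$ with $n=d_k>\ell$. The function $\lambda^\ell u_k$ is $O(\lambda^{\ell-n-1})$ and differs from $Q_k\lambda^\ell\omega\phi$ by a polynomial. By Cauchy's estimate on $|\lambda|=1.01$, its coefficient of $\lambda^{-s}$, $s\ge1$, has modulus at most $C\|Q_k\|(1.01)^s$. Summing over $s>n-\ell$ gives
$$\|u_k\|\le C\|Q_k\|(1.01/40)^n .$$
Since $(5/2)^4\cdot1.01/40<0.99$, we obtain an index $j=j(k)<k$ with
$$|\omega^2r_jr_{j+1}|\le C(0.99)^n\qquad\text{for }|\lambda|\ge200. \tag{17}$$
No $r_j$ vanishes identically, so $j(k)\to\infty$.

Put $\chi_j=\chi(\phi,P_j/Q_j)$. By (3) and the triangle inequality,
$$\chi_j\chi_{j+1}=\frac{|r_jr_{j+1}|}{1+|\phi|^2}\;\chi\Big(\frac{P_j}{Q_j},\frac{P_{j+1}}{Q_{j+1}}\Big)\le\frac{|r_jr_{j+1}|}{1+|\phi|^2}\,(\chi_j+\chi_{j+1}).$$
Therefore
$$\min(\chi_j,\chi_{j+1})\le\frac{2|\omega^2r_jr_{j+1}|}{|\omega|^2+|\omega\phi|^2},$$
and by continuity this holds at the poles as well. The denominator is bounded below on $200\le|\lambda|\le\infty$. The two convergents are $\pi_{n'}$ and $\pi_{n'+1}$, where $n'=d_{j+1}-1<n$ and $n'\to\infty$. So (17) proves the first assertion.

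If $f$ is meromorphic in $\mathbb C$, apply the first assertion to $f(200sz)$ for $s=1,2,\dots$. Choose increasing indices $n_s$ for which the minimum is less than $1/s$ on $|z|\le s$. ∎

**Corollary 2.** *Under the hypotheses of theorem 3, at each point with $|z|\le1/200$ some subsequence of $[n/n](z)$ converges to $f(z)$ on the sphere, at a geometric rate. If $f$ is meromorphic in $\mathbb C$, this holds at every point of the plane.*

**Remark 2:** In theorem 3 the choice between the two approximants may depend on both $n$ and $z$. We do not claim that finitely many fixed subsequences serve all points.

Let $\rho_*$ be the largest radius such that, for every $f$ holomorphic in the unit disk and every $|z|<\rho_*$, some subsequence of $[n/n](z)$ converges to $f(z)$. Corollaries 1 and 2 give
$$1/200\le\rho_*<1 .$$
We have not tried to optimize either bound. What is the value of $\rho_*$?

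## References

1. J. Aguilar and J. M. Combes, *A class of analytic perturbations for one-body Schrödinger Hamiltonians*, Comm. Math. Phys. **22** (1971).
2. A. I. Aptekarev, V. Kaliaguine and W. Van Assche, *Criterion for the resolvent set of nonsymmetric tridiagonal operators*, Proc. Amer. Math. Soc. **123** (1995).
3. G. A. Baker, Jr., *Counter-examples to the Baker–Gammel–Wills conjecture and patchwork convergence*, J. Comput. Appl. Math. **179** (2005).
4. G. A. Baker, Jr. and P. Graves-Morris, *Padé Approximants*, 2nd ed., Cambridge University Press, 1996.
5. B. Beckermann, *On the convergence of bounded J-fractions on the resolvent set of the corresponding second order difference operator*, J. Approx. Theory **99** (1999).
6. B. Beckermann and V. Kaliaguine, *The diagonal of the Padé table and the approximation of the Weyl function of second-order difference operators*, Constr. Approx. **13** (1997).
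7. V. S. Buslaev and A. A. Fedotov, *The complex WKB method for the Harper equation*, St. Petersburg Math. J. **6** (1995).
8. V. I. Buslaev, *On the Baker–Gammel–Wills conjecture in the theory of Padé approximants*, Sb. Math. **193** (2002), 811–823.
9. S. Demko, W. F. Moss and P. W. Smith, *Decay rates for inverses of band matrices*, Math. Comp. **43** (1984).
10. A. Fedotov and E. Shchetka, *Difference equations in the complex plane: quasiclassical asymptotics and Berry phase*, arXiv:1910.09445.
11. D. S. Lubinsky, *Rogers–Ramanujan and the Baker–Gammel–Wills (Padé) conjecture*, Ann. of Math. **157** (2003), 847–889.
12. D. S. Lubinsky, *Reflections on the Baker–Gammel–Wills (Padé) conjecture*, in Analytic Number Theory, Approximation Theory, and Special Functions, Springer, 2014.
13. E. M. Nikishin and V. N. Sorokin, *Rational Approximations and Orthogonality*, Amer. Math. Soc., 1991.
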